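\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\CO}{\mathcal O}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\dif}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}

\title[Volumes and minimal rational curves]{The volume of a K-semistable Fano manifold
and the degree of its minimal rational curves}
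\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if an $n$-dimensional K-semistable Fano manifold $X$ contains a minimal
rational curve of degree $d$, then its anticanonical volume is at most that of
$\IP^{d-1}\times\IP^{n-d+1}$. Equality holds only for this product and, when $d=n$, for
the smooth quadric. This answers a question of Li and Miao. The proof uses the second
fundamental form of the variety of minimal rational tangents to choose a valuation and
to count sections.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

K-semistability restricts the volume $(-K_X)^n$ of an $n$-dimensional Fano manifold $X$.
Fujita \cite{Fuj18} showed that it is at most $(n+1)^n$, with equality only for $\IP^n$.
Li and Miao \cite{LM25} showed that the next value is $2n^n$, attained exactly by
$\IP^1\times\IP^{n-1}$ and the smooth quadric $Q^n$. Both results have been extended to
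K\"ahler manifolds with a positive lower bound on Ricci curvature, the first by Zhang
\cite{Zha22} and the second by Li, Miao and Zhang \cite{LMZ26}. A proof of the ODP
conjecture, which carries the bound $2n^n$ over to singular varieties, has been announced
in \cite{OAI26}. We do not use it.

The bound $2n^n$ was obtained by testing K-semistability along rational curves. As in
\cite{LM25}, a \emph{minimal rational curve of degree $d$} is a morphism
$f\colon\IP^1\to X$ with
\begin{equation}\label{eq-split}
f^*T_X\cong\CO(2)\oplus\CO(1)^{\oplus(p-1)}\oplus\CO^{\oplus q},
\qquad p=d-1,\quad q=n-d+1 .
\end{equation}
Every Fano manifold contains one \cite[IV.2.10]{Kol96}. Put
\[
c_p=\binom np(p+1)^p(q+1)^q=(-K_{\IP^p\times\IP^q})^n .
\]
Li and Miao ask in \cite[\S4.5]{LM25} whether $(-K_X)^n\le c_{d-1}$. Their results give
this for $d\in\{2,n,n+1\}$, and the range $3\le d\le n-1$ is left open there. We answer
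the question for all $n$ and $d$, and determine the case of equality.

\begin{thm}\label{thm-main}
Let $X$ be an $n$-dimensional K-semistable Fano manifold that contains a minimal rational
curve of degree $d$. Then
\[
(-K_X)^n\le\binom{n}{d-1}\,d^{\,d-1}\,(n-d+2)^{n-d+1}.
\]
Equality holds if and only if $X\cong\IP^{d-1}\times\IP^{n-d+1}$, or $d=n$ and
$X\cong Q^n$.
\end{thm}

One has $c_p=c_{n-p}$ and $c_0>c_1=2n^n>c_2>\dots>c_{\lfloor n/2\rfloor}$
\cite[\S3]{LM25}. Let $l_X$ be the least degree of a minimal rational curve. Since
$l_X\le n$ unless $X\cong\IP^n$ \cite{CMS02}, the bound $2n^n$ is the case $k=1$ of the
following immediate consequence.

\begin{cor}
Let $1\le k\le n/2$. A K-semistable Fano $n$-fold with $k+1\le l_X\le n+1-k$ has volume
at most $c_k$. Among those with $l_X=k+1$, the largest volume is attained by
$\IP^k\times\IP^{n-k}$ and by no other.
\end{cor}

By Stirling's formula $c_k/n^n$ has order $k^{-1/2}$, so the gain over $2n^n$ is an
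unbounded factor. The inequality itself holds for singular varieties and for other
polarizations.

\begin{thm}\label{thm-pol}
Let $X$ be a projective klt variety of dimension $n$, and let $L$ be an ample
$\IQ$-Cartier divisor with $\delta(L)\ge1$. Let $f$ be a minimal rational curve of degree
$d$ in the smooth locus of $X$, with $\deg f^*L\le d$. Then $L^n\le c_{d-1}$.
\end{thm}

This refines the volume inequality of \cite{LMZ26} for K\"ahler manifolds in the same way.

\begin{cor}\label{cor-ric}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ with
$\mathrm{Ric}(\omega)\ge\omega$. If $X$ contains a minimal rational curve of degree $d$,
then $\int_X\omega^n\le(2\pi)^nc_{d-1}$.
\end{cor}

We characterize equality only in Theorem \ref{thm-main}. For $d=n$ and $d=n+1$ that
characterization is quoted from \cite{LM25} and \cite{Fuj18}. The inequalities are proved
without any classification of Fano manifolds.

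We describe the method. Li and Miao use a weighted blowup of the curve, with weight $1$ on
the summands $\CO(1)$ and weight $2$ on the summands $\CO$. The bound $c_p$ would follow
if the second weight could tend to infinity, but their count of sections breaks down for
weights above $2$, as Zhuang observed (see \cite[\S4.3]{LM25}). The first obstruction is
a system of quadrics: the second fundamental form of the variety of minimal rational
tangents (VMRT). If it vanishes identically, the curves are tangent to a foliation of rank
$p$, and a leaf gives the bound $c_p$. If it does not, the quadrics impose additional
conditions on sections. We then choose the weights according to the codimension of their
zero set, and compare the section ring with that of an intersection of quadrics or of the
Grassmannian $G(2,5)$. For $q\ge2$ the resulting bound is strictly below $c_p$.

The use of valuations along minimal rational curves is due to \cite{LM25}, and Proposition
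\ref{prop-count} is a dual form of the volume estimate of \cite{Fuj18,LM25}. The second
fundamental form of the VMRT is a standard tool in the work of Hwang and Mok
\cite{HM04,Mok08}. The foliation attached to a linear VMRT appears in \cite{Ara06,Hwa07}.
Minimal rational curves are used to bound multiplicities of divisors in \cite{HK05}.

Section \ref{sec-pre} recalls K-stability and sets up the count of sections. Section
\ref{sec-lin} treats the linear case, including equality. Section \ref{sec-nonlin} treats
the nonlinear case, completes the proofs, and ends with examples and questions. The
numerical inequalities are verified in Appendix \ref{app}.

\section{Preliminaries}\label{sec-pre}

We work over $\IC$ and write $x_+=\max\{x,0\}$. Unless stated otherwise, $X$, $L$, $f$ are
as in Theorem \ref{thm-pol}, $p$ and $q$ are as in \eqref{eq-split}, and $k$ is a
sufficiently divisible positive integer.

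\subsection{K-stability}

Let $v$ be a divisorial valuation with log discrepancy $A(v)$, and put $N_k=h^0(X,kL)$.
Let $S_k(v)$ be the maximum of $\frac1{kN_k}\sum_iv(\sigma_i)$ over all bases $(\sigma_i)$
of $H^0(X,kL)$. It is attained by any basis adapted to the filtration defined by $v$. The
limit $S(v)=\lim S_k(v)$ exists, and $\delta(L)=\inf_vA(v)/S(v)$ \cite{BJ20}. A
$\IQ$-Fano variety is K-semistable if and only if $\delta(-K_X)\ge1$ \cite{Fuj19,Li17}.
For the equality case we need the following.

\begin{thm}[{\cite[Theorem 4.1]{BX19}, \cite[Lemma 3.1]{LWX21}}]\label{thm-BX}
Let $X$ be a K-semistable $\IQ$-Fano variety and $v$ a divisorial valuation with
$A(v)=S(v)$ for $L=-K_X$. Then $\gr_v\bigoplus_kH^0(X,kL)$ is finitely generated. Its
$\Proj$ is the central fibre of a special test configuration of $X$, and is a
K-semistable $\IQ$-Fano variety.
\end{thm}

\subsection{Minimal rational curves}

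Let $H$ be a small neighbourhood of $f$ in $\mathrm{Hom}(\IP^1,X)$. It is smooth, it
consists of minimal rational curves, and $\mathrm{ev}\colon g\mapsto g(0)$ is a submersion
on it. We take its fibres to be connected. For $g\in H$ let $T_g^+\subset g^*T_X$ be the
subbundle $\CO(2)\oplus\CO(1)^{\oplus(p-1)}$.

Let $t$ be the affine coordinate on $\IP^1$. Let $e_i$ be a nonzero section of the $i$-th
summand $\CO(1)$ in \eqref{eq-split} that vanishes at $\infty$, and let $e_j'$ generate
the $j$-th summand $\CO$. Choose coordinates on $H$ in which $\mathrm{ev}$ is a linear
projection, and take the linear slice tangent to the sections $te_i$ and $e'_j$. This
gives a holomorphic map
\[
F\colon\IP^1\times\mathbb D\to X,\qquad F(t,0,0)=f(t),\quad F(0,s,u)=F(0,0,u),
\]
where $\mathbb D$ is a polydisc with coordinates $s=(s_1,\dots,s_{p-1})$ and
$u=(u_1,\dots,u_q)$. Let $\fs$ and $\fu$ be the ideals generated by the $s_i$ and by the
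$u_j$ in $\IC\{t,s,u\}$.

\begin{lem}\label{lem-normal}
There are analytic coordinates $(\tau,z_1,\dots,z_{p-1},y_1,\dots,y_q)$ centred at $f(0)$
and quadratic forms $Q_j(s)$ such that
\begin{equation}\label{eq-normal}
\begin{gathered}
F^*\tau\in t+t\fs,\qquad F^*z_i\in ts_i+t\fs(\fs+\fu),\\
F^*y_j\in u_j+tQ_j(s)+t\fs(\fs^2+\fu).
\end{gathered}
\end{equation}
After replacing $f$ by a member of $H$, we may assume that one of the following holds.
\begin{enumerate}
\item[(L)] The spaces $T_g^+(0)$, $g\in H$, are the tangent spaces of a foliation near
$f(0)$ with leaves $\{y=\mathrm{const}\}$, and $F^*y_j=u_j$ for all $j$.
\item[(N)] Some $Q_j$ is nonzero.
\end{enumerate}
\end{lem}

\begin{proof}
The map $(t,u)\mapsto F(t,0,u)$ is an immersion at $0$, and the $e_i$ are transverse to
it. Choose coordinates with $F(t,0,u)=(t,0,u)$ and $\partial/\partial z_i=e_i$ along the
curve. The components of $F-(t,0,u)$ vanish on $\{t=0\}$ and on $\{s=0\}$, and
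$\partial_{s_i}F(t,0,0)=te_i$. This gives the first two formulas, and
\[
F^*y_j\in u_j+tQ_j(s)+t^2Q_j'(t,s)+t\fs(\fs^2+\fu)
\]
with $Q'_j$ quadratic in $s$. Replacing $y_j$ by $y_j-Q_j'(\tau,z)$ gives the third.

A section of $g^*T_X$ that vanishes at $0$ lies in $T_g^+$. So for $g=F(\cdot,s,0)$ the
space $T_g^+(0)$ is spanned by $\partial_tF(0,s,0)$ and its $s$-derivatives. Their
$y$-components are $Q(s)+O(|s|^3)$ and $\partial_{s_i}Q(s)+O(|s|^2)$. Up to
reparametrization of $\IP^1$, these $g$ fill the fibre of $\mathrm{ev}$ through $f$.
Hence, if all $Q_j$ vanish, then $g\mapsto T^+_g(0)$ has derivative zero at $f$ along this
fibre.

Suppose that (N) fails for every member of $H$. Then $T_g^+(0)$ depends only on $g(0)$,
and defines a distribution $D$ of rank $p$ near $f(0)$. Translating $t$ shows that
$D_{g(t)}=T_g^+(t)$ for small $t$. Therefore $\partial_tF$ and the $\partial_{s_i}F$ lie
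in $D$. As $F$ is a local biholomorphism at $(t,0,0)$ for small $t\ne0$, integral
manifolds of $D$ fill an open set, and so $D$ is integrable. Replace the $y_j$ by the
first integrals of $D$ with $y_j(F(0,0,u))=u_j$. Then $F^*y_j=u_j$, which is (L).
\end{proof}

The $Q_j$ form the second fundamental form of the VMRT at the tangent direction of $f$.
The shape of \eqref{eq-normal} is preserved by linear changes of $s$ (and $z$) and of $u$
(and $y$).

\subsection{Leading forms}

In case (N), a \emph{system of weights} consists of rational numbers $a_i\in[1,2]$ and
$b_j\in[2,3]$ and an integer $0\le h\le q$. We require that every monomial of $Q_j$ have
weight at least $b_j$ when $s_i$ has weight $a_i$. For $j\le h$ let $P_j$ be the part of
$Q_j$ of weight exactly $b_j$, and for $j>h$ let $P_j=0$. In case (L) we take $a_i=0$,
$b_j=1$, $h=0$ and $P_j=0$.

Let $v$ be the monomial valuation with weights $0,a_i,b_j$ on $\tau,z_i,y_j$. Put
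$A=\sum a_i+\sum b_j$ and
\[
R_m=\{G\in\IC[\tau,z,y]:\ \deg_tG(t,ts,u+tP(s))\le m\}.
\]
Let $R_{m,\lambda}\subset R_m$ be the part of weight $\lambda$. If $\widetilde G(t,s,u)$
is the substituted polynomial, then $G=\widetilde G(\tau,z/\tau,y-P(z)/\tau)$. So elements
of $R_m$ have degree at most $m$ in $\tau$.

\begin{prop}\label{prop-count}
For every $\theta>0$,
\begin{equation}\label{eq-count}
\theta\,\frac{L^n}{n!}\le\limsup_{k\to\infty}\frac1{k^n}\sum_\lambda
\Big(A+\theta-\frac\lambda k\Big)_+\dim R_{kd,\lambda}.
\end{equation}
\end{prop}

\begin{proof}
Give the variables the following pairs of weights, ordered lexicographically:
\[
t,\tau:(0,2),\quad s_i:(a_i,2),\quad z_i:(a_i,4),\quad
u_j,y_j:\begin{cases}(b_j,6)&j\le h,\\(b_j,5)&j>h.\end{cases}
\]
The \emph{leading form} of a nonzero power series is the sum of its terms of least weight.
It is a polynomial, since the second weights are positive.

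The leading forms of $F^*\tau$, $F^*z_i$, $F^*y_j$ are $t$, $ts_i$, $u_j+tP_j(s)$. In case
(L) this is clear. In case (N) we inspect \eqref{eq-normal}. Monomials of $t\fs$ have
positive first weight. Monomials of $t\fs(\fs+\fu)$ have first weight $\ge2\ge a_i$ and
second weight $\ge6$. Monomials of $t\fs(\fs^2+\fu)$ have first weight $\ge3\ge b_j$ and
second weight $\ge8$. Monomials of $tQ_j$ have first weight $\ge b_j$ and second weight
$6$. This proves the claim.

These $n$ leading forms are algebraically independent. So if a function has leading form
$G$, its pullback has leading form $G(t,ts,u+tP(s))$.

Trivialize $kL$ near $f(0)$. The bundle $F^*(kL)$ is the pullback of a line bundle of
degree at most $kd$ on $\IP^1$. Hence the pullback of a section of $kL$ is, up to a unit,
a polynomial in $t$ of degree at most $kd$ with coefficients in $\IC\{s,u\}$. It follows
that leading forms of sections lie in $R_{kd}$. Choose a basis $(\sigma_i)$ of $H^0(X,kL)$
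with linearly independent leading forms. Then at most $\dim R_{kd,\lambda}$ of the
$\sigma_i$ have $v(\sigma_i)=\lambda$.

Let $v_\ep$ be obtained from $v$ by adding a rational $\ep>0$ to every weight. Its weights
are positive, so it is unchanged when the coordinates are replaced by algebraic ones that
agree with them to high order. Thus $v_\ep$ is divisorial and $A(v_\ep)=A+n\ep$. Since
$v\le v_\ep$ on sections and $\delta(L)\ge1$, we get
$\limsup\frac1{kN_k}\sum v(\sigma_i)\le A$. Therefore
\begin{equation}\label{eq-chain}
(\theta-o(1))N_k\le\sum_i\Big(A+\theta-\frac{v(\sigma_i)}k\Big)
\le\sum_i\Big(A+\theta-\frac{v(\sigma_i)}k\Big)_+ ,
\end{equation}
and \eqref{eq-count} follows.
\end{proof}

\section{Linear varieties of minimal rational tangents}\label{sec-lin}

\begin{prop}\label{prop-lin}
In case {\rm(L)} we have $L^n\le c_p$. If $X$ is a K-semistable Fano manifold, $L=-K_X$,
$q\ge1$ and equality holds, then $X\cong\IP^p\times\IP^q$.
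\end{prop}

\begin{proof}
Here $A=q$, and $R_m$ consists of the polynomials of degree at most $m$ in $(\tau,z)$.
With $\theta=1$, \eqref{eq-count} reads
\[
\frac{L^n}{n!}\le\frac{d^p}{p!}\int_{\IR_{\ge0}^q}\Big(q+1-\sum\beta_j\Big)_+\dif\beta
=\frac{(p+1)^p}{p!}\cdot\frac{(q+1)^q}{q!}=\frac{c_p}{n!}.
\]

Assume equality. The restriction of $H^0(X,kL)$ to the leaf $\{y=0\}$ has dimension at
most $\dim R_{kd,0}=O(k^p)$. So the Zariski closure $Y$ of the leaf has dimension $p$.
Moving $f$ in $H$, we may assume that $f(0)$ is a smooth point of $Y$. Then $v=\ord_Y$ and
$A(v)=q$.

Both inequalities in \eqref{eq-chain} are now equalities up to $o(k^n)$. The first gives
$S(v)=A(v)$. The second shows that the pseudoeffective threshold of $v$ is at most $q+1$.
So the space $\Lambda_k$ of leading forms of sections of $kL$ satisfies
\[
\Lambda_k\subset W_k:=\IC[\tau,z]_{\le kd}\otimes\IC[y]_{\le k(q+1)}
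=H^0(\IP^p\times\IP^q,-kK_{\IP^p\times\IP^q}),
\]
and $\dim\Lambda_k/\dim W_k\to1$.

By Theorem \ref{thm-BX}, $v$ degenerates $X$ to a K-semistable $\IQ$-Fano variety $X_0$.
Invert in the graded ring a section that does not vanish at $f(0)$. This shows that $X_0$
contains, as an open set, the normal bundle of $Y$ over a neighbourhood of $f(0)$. So
$(\tau,z,y)$ are coordinates at a smooth point of $X_0$. Let $v'$ be the monomial
valuation on $X_0$ with weights $2,4,5$ on $\tau,z_i,y_j$. Its associated graded ring is
$\bigoplus\Lambda_k$. Hence $S(v')$ is the limit of the average weight on $W_k$, divided
by $k$. The polytope of $\bigoplus W_k$ is a product of two simplices with barycentre
$(1,\dots,1)$, so
\[
S(v')=2+4(p-1)+5q=A(v').
\]
By Theorem \ref{thm-BX} again, $\bigoplus\Lambda_k$ is finitely generated, and $X_0$
degenerates to the normal variety $X_1=\Proj\bigoplus\Lambda_k$.

Choose $k$ such that $\Lambda_k$ generates $\bigoplus_m\Lambda_{mk}$. If $\Lambda_k$ had a
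base point on $\IP^p\times\IP^q$, then $\Lambda_{mk}$ would vanish there to order $m$.
This contradicts $\dim\Lambda_{mk}/\dim W_{mk}\to1$. We thus get a morphism
$\IP^p\times\IP^q\to X_1$. It is finite, because it pulls back an ample class to an ample
class. It has degree one, because the volumes agree. So it is an isomorphism. Since
$\IP^p\times\IP^q$ is rigid, first $X_0$ and then $X$ is isomorphic to it.
\end{proof}

\section{Volume estimates in the nonlinear case}\label{sec-nonlin}

In the first three subsections we are in case (N), and we put $\rho=L^n/c_p$. The goal is
the following.

\begin{prop}\label{prop-nonlin}
In case {\rm(N)} we have $\rho\le1$, and $\rho<1$ if $q\ge2$.
\end{prop}

\subsection{Model algebras}

Let $B_m=R_m\cap\IC[\tau,z,y_1,\dots,y_h]$, so that $R_m=B_m[y_{h+1},\dots,y_q]$. Put
$B=\bigoplus_mB_m$, $K=d+h$, and, for $0\le\mu<1$,
\[
M(\mu)=\lim_{\ep\to0^+}\ep^K\sum_{m,\lambda}\dim B_{m,\lambda}\,
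e^{-\ep(m+\mu(\lambda-m))}.
\]

\begin{lem}\label{lem-model}
In each case below, $B$ is generated in degree one and has dimension $K$.
\begin{enumerate}
\item If $P_1,\dots,P_h$ is a regular sequence, then
\[
M(\mu)=\frac1{(1-\mu)^2}\prod_{i=1}^{p-1}\frac1{1+(a_i-1)\mu}
\prod_{j=1}^h\frac{2+(b_j-2)\mu}{(1+(b_j-1)\mu)^2}.
\]
\item If $h=2$, $(P_1,P_2)=(s_1^2,s_1s_2)$, all $a_i=1$ and $b_1=b_2=2$, then
\[
M(\mu)=\frac{5+\mu}{(1-\mu)^2(1+\mu)^3(1+2\mu)}.
\]
\item If $h=2$, $(P_1,P_2)=(s_1s_2,s_1s_3)$, $a_1=2$, the other $a_i=1$ and $b_1=b_2=3$,
then
\[
M(\mu)=\frac{5+5\mu+2\mu^2}{(1-\mu)^2(1+\mu)(1+2\mu)^3(1+3\mu)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
In case (1) let
\[
B'=\IC[t_0,t_1,z,y_j,y_j'\ (j\le h)]\big/\big(t_0y_j'-t_1y_j+P_j(z)\big).
\]
All generators have degree one, $t_0$ and $t_1$ have weight $0$, and $y'_j$ has weight
$b_j$. Modulo $t_0,t_1$ the equations become the $P_j$. So $B'$ is a complete intersection
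on which $t_0,t_1$ is a regular sequence.

In cases (2) and (3) write $P_j(z)=z_1\zeta_j$, where $(\zeta_1,\zeta_2)$ is $(z_1,z_2)$
or $(z_2,z_3)$. Add a generator $w$ of weight $b_1+1$, and define $B'$ by the Pl\"ucker
relations of $G(2,5)$, with
\[
p_{12}=t_0,\ \ p_{13}=t_1,\ \ p_{23}=z_1,\ \ p_{1,3+j}=\zeta_j,\ \ p_{2,3+j}=y_j,\ \
p_{3,3+j}=y'_j,\ \ p_{45}=w .
\]
These include the relations $t_0y_j'=t_1y_j-P_j(z)$. In case (3), $B'$ is a polynomial
ring over the Pl\"ucker ring. In case (2), it is a polynomial ring over the quotient of
the Pl\"ucker ring by $p_{23}-p_{14}$. In both cases it is Cohen--Macaulay. The locus
$p_{12}=p_{13}=0$ in $G(2,5)$ has two components, both of codimension two, and neither
lies in $\{p_{23}=p_{14}\}$. So again $t_0,t_1$ is a regular sequence.

In all cases, therefore, $B'=B'[t_0^{-1}]\cap B'[t_1^{-1}]$. The degree zero part of
$B'[t_0^{-1}]$ is $\IC[\tau,z,y]$, where we set $t_0=1$ and $t_1=\tau$. Under the
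substitution $\tau=t$, $z=ts$, $y=u+tP(s)$ we have $y_j'=tu_j$. So the degree zero part of
$B'[t_1^{-1}]$ is $\IC[t^{-1},s,u]$. Hence $B'_m=t_0^mB_m$, that is, $B'\cong B$.

Formula (1) is now the Hilbert series of a complete intersection. For (2) and (3), the
standard monomial basis of the Pl\"ucker ring shows that $M$ is a sum over the five
maximal chains of Pl\"ucker coordinates. Each chain contributes the product of
$(1+(\lambda-1)\mu)^{-1}$ over the weights $\lambda$ of its members. Variables and
equations of degree one and weight one contribute the factor $1$. With $\beta=b_1-1$, the
sum is
\[
\frac{1}{(1-\mu)^2(1+\beta\mu)^2(1+(\beta+1)\mu)}
\Big(1+\frac2{1+\beta\mu}+\frac2{(1+\beta\mu)(1+(\beta-1)\mu)}\Big).\qedhere
\]
\end{proof}

\subsection{Two estimates}

Let $B$ be as in Lemma \ref{lem-model}. Passing to an initial monomial ideal shows that
the measures $m^{1-K}\sum_\lambda\dim B_{m,\lambda}\,\delta_{\lambda/m-1}$ converge to a
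compactly supported measure $\nu$ on $[-1,\infty)$. Summing over $m$ gives
\begin{equation}\label{eq-M}
M(\mu)=\Gamma(K)\int(1+\mu\xi)^{-K}\dif\nu(\xi).
\end{equation}
For a function $g(x)$ put $\langle g\rangle=\Gamma(d)\,d^h\int g(d\cdot\xi)\,\dif\nu(\xi)$.
Set
\[
N=q+1-h,\qquad A_0=\sum_i(a_i-1)-2+\sum_{j\le h}b_j ,
\]
so that $A=d+A_0+\sum_{j>h}b_j$. In \eqref{eq-count}, integrate first over the exponents
of the $N-1$ free variables $y_j$, $j>h$. Dividing by $\theta c_p/n!$ gives our first
estimate:
\begin{equation}\label{eq-master}
\rho\le\frac{q!}{(q+1)^q}\cdot
\frac{\big\langle(\theta+A_0+\sum_{j>h}b_j-x)_+^N\big\rangle}{\theta\,N!\,\prod_{j>h}b_j}.
\end{equation}
If $M(\mu)=\sum_im_i(-\mu)^i$, then \eqref{eq-M} gives the moments
\begin{equation}\label{eq-mom}
\langle x^i\rangle=i!\,m_i\,\pi_{h+i},\qquad\pi_j=\prod_{l=0}^{j-1}(1+l/d)^{-1}.
\end{equation}

The second estimate separates the dependence on $d$ from the dependence on $q$. Put
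\begin{gather*}
\varphi(x)=x-1-\log x,\qquad\kappa(j)=\frac{j^je^{-j}}{j!},\qquad
\sigma_h(q)=\log\frac{\kappa(q+1-h)}{\kappa(q+1)},\\
\ell(\mu)=A_0\mu-h+\log M(\mu).
\end{gather*}

\begin{lem}\label{lem-exp}
Let $0<\mu\le\frac12$ and $0\le\chi\le h$. Assume that $\chi=h$, or that
$-xM'(x)/M(x)\le\chi$ for $0<x\le\mu$. Then
\begin{equation}\label{eq-exp}
\log\rho\le\Delta+\sigma_h(q)+\sum_{j>h}\varphi(b_j\mu)+\ell(\mu),
\end{equation}
where
\[
\Delta=\sum_{j=d}^{d+h-1}\frac1{2j+\frac12}-\frac{(h-\chi)^2}{2d+\frac23(h-\chi)} .
\]
The same holds with $M$ replaced throughout by a larger function.
\end{lem}

\begin{proof}
Take $\theta=1/\mu$ in \eqref{eq-master} and use $x_+^N\le(N/e\mu)^Ne^{\mu x}$. This gives
\[
\log\rho\le\sigma_h(q)+\sum_{j>h}\varphi(b_j\mu)+A_0\mu-h+\log\langle e^{-\mu x}\rangle .
\]
Put $\alpha=h-\chi$ and $\zeta=1+\alpha/d$. Apply $e^{-w}\le(K/ew)^K$ with
$w=d(\zeta+\mu\xi)>0$. By \eqref{eq-M},
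\[
\langle e^{-\mu x}\rangle\le\frac{K\kappa(K)}{d\,\kappa(d)}\,e^{\alpha}\zeta^{-K}M(\mu/\zeta)
\le\frac{K\kappa(K)}{d\,\kappa(d)}\,e^{\alpha}\zeta^{-(d+\alpha)}M(\mu),
\]
since the assumption gives $M(\mu/\zeta)\le\zeta^\chi M(\mu)$. The logarithm of the first
factor is $\sum_{j=d}^{K-1}\big((j+1)\log(1+1/j)-1\big)$, and its $j$-th term is at most
$\frac1{2j}-\frac1{6j^2}+\frac1{12j^3}\le1/(2j+\frac12)$. Finally, by Jensen's inequality,
\[
(d+\alpha)\log\zeta-\alpha=\int_0^\alpha\frac{\alpha-w}{d+w}\,\dif w
\ge\frac{\alpha^2/2}{d+\alpha/3}.\qedhere
\]
\end{proof}

\subsection{The choice of weights}

Let $\CQ$ be the span of the $Q_j$. Let $r=\dim\CQ$, so $1\le r\le q$, and let $\eta$ be
the codimension of the zero set of $\CQ$ in $\IC^{d-2}$.

\begin{lem}\label{lem-types}
After linear changes of $s$ and $u$, there is a system of weights of one of the following
types. Weights that are not mentioned are $a_i=1$ and $b_j=3$. In types {\rm I} and
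{\rm IV--VII}, the sequence $P_1,\dots,P_h$ is regular.
\begin{enumerate}
\item[I.] $r=1$. Here $h=1$ and $b_1=2$.
\item[II.] $r=2$. Here $h=2$ and $b_1=b_2=2$.
\item[III.] $r\ge3$, $\eta=1$. Here $d\ge5$, and we are in Lemma \ref{lem-model}(3).
\item[IV.] $r\ge3$, $\eta=2$. Here $h=2$, and one of the following holds:
\begin{enumerate}
\item[(a)] $a_1=a_2=2$, and $d\ge6$;
\item[(b)] $a_i=\frac32$ for $i\le\min\{4,d-2\}$, and $d\ge4$;
\item[(c)] $b_1=2$, one or two of the $a_i$ equal $2$, and $d\ge5$.
\end{enumerate}
\item[V.] $\eta=3$, and $r\le9$ or $d\le24$. Here $h=3$ and $b_j=2$ for $j\le r$. The
other $b_j$ may be chosen freely in $[2,3]$.
\item[VI.] $\eta=3$, $r\ge10$, $d\ge25$. Here $h=2$, and one of the following holds:
\begin{enumerate}
\item[(a)] $a_1=a_2=a_3=2$;
\item[(b)] the weights are as in {\rm IV(c)};
\item[(c)] $a_1=2$, $b_1=b_2=2$ and $b_3\in\{2,3\}$.
\end{enumerate}
\item[VII.] $\eta\ge4$. Here $h=4$ and all $b_j=2$.
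\end{enumerate}
\end{lem}

\begin{proof}
We can arrange $Q_j=0$ for $j>r$, and $\eta$ general members of $\CQ$ form a regular
sequence. This settles I, II, V and VII. If $\eta=1$ and $r\ge3$, then $\CQ$ is $s_1$
times a space of linear forms of dimension at least three. That space contains two forms
independent modulo $s_1$, which we call $s_2,s_3$. This gives III.

For IV and VI we use the following construction. Let $U$ be the span of some of the
variables $s_i$, and give these weight $2$. Let $\overline\CQ$ be the image of $\CQ$
modulo $U$. Choose the $Q_j$ so that some of them map to a basis of $\overline\CQ$ and the
rest lie in the ideal $(U)$. Give the former $b_j=2$ and the latter $b_j=3$. The part of
$Q_j$ of weight $b_j$ is then its reduction modulo $U$ in the first case. In the second
case it is its \emph{mixed part}, which is bilinear in $U$ and the other variables.

Let $Z$ be an irreducible component of codimension $\eta$ of the zero set of $\CQ$. Unless
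stated otherwise, $U$ is the space of linear forms vanishing on $Z$. Put $c=\eta-\dim U$.
Then $Z$ is nondegenerate of codimension $c$ in $\{U=0\}$, and the zero set of
$\overline\CQ$ there has codimension $c$. By Castelnuovo's lemma,
$\dim\overline\CQ\le\binom{c+1}2$. In particular $c\le2$, since $r\ge10$ when $\eta=3$.

\emph{The case $c=1$.} Here $\overline\CQ$ is spanned by one irreducible quadric. Since
$r-1>\dim\Sym^2U$, some member of $\CQ\cap(U)$ has a nonzero mixed part. It is coprime to
that quadric. We get IV(c) or VI(b).

\emph{The case $c=2$, $\eta=3$.} Here $\dim U=1$, $\dim\overline\CQ\le3$, and
$\overline\CQ$ contains two coprime forms. We get VI(c).

\emph{The case $c=2$, $\eta=2$.} Here $Z$ is a component of a complete intersection of two
quadrics and lies on a third independent quadric. So it has degree $3$. By the
classification of varieties of minimal degree \cite{EH87}, $\CQ$ is spanned by the
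$2\times2$ minors of one of
\[
\begin{pmatrix}s_1&s_2&s_3\\s_2&s_3&s_4\end{pmatrix},\qquad
\begin{pmatrix}s_1&s_3&s_4\\s_2&s_4&s_5\end{pmatrix},\qquad
\begin{pmatrix}s_1&s_3&s_5\\s_2&s_4&s_6\end{pmatrix}.
\]
Whenever $\eta=2$ and $\CQ$ involves at most four variables, as for the first matrix, we
have IV(b). For the other two matrices, $U=\langle s_1,s_2\rangle$ gives IV(c).

\emph{The case $c=0$.} Here $\CQ\subset(U)$. If two mixed parts are coprime, we get IV(a)
or VI(a). Otherwise the mixed parts are all zero or have a common irreducible factor,
which is bihomogeneous.

Let $\eta=3$. The mixed parts span a space of dimension at least $r-6\ge4$, so the factor
is a linear form in $U$, say $s_1$. Then $\CQ\subset(s_1)+\Sym^2\langle s_2,s_3\rangle$,
and taking $U=\langle s_1\rangle$ gives VI(c).

Let $\eta=2$. If the mixed parts are zero, or the factor is not in $U$, then $\CQ$
involves at most four variables. Otherwise we may assume that $\CQ$ is spanned by
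$s_2^2+s_1l$ and $s_1E$, where $l$ is a linear form and $E$ is a space of linear forms. If
$E\subset\langle s_1,s_2\rangle$, then $\CQ$ involves at most three variables. If not,
then $U=\langle s_1\rangle$ gives IV(c), with $P_1=s_2^2$ and $P_2=s_1s_3$.

The lower bounds on $d$ follow by counting the variables that occur.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-nonlin}]
In type I we have $M=2(1-\mu^2)^{-2}$, $A_0=0$ and $N=q$. If $q=1$, letting
$\theta\to\infty$ in \eqref{eq-master} gives $\rho\le\langle1\rangle/2=1$. If $q\ge2$,
then $\theta=3$ gives
\[
\rho\le\Big(\frac q{q+1}\Big)^q\Big\langle\Big(1-\frac x{3q}\Big)_+^q\Big\rangle .
\]
Put $\alpha=\sqrt{1-1/q}$. For all real $w$,
\[
(1+w/q)_+^q+(1-w/q)_+^q\le2\cosh(\alpha w).
\]
For $|w|\le q$ this follows by comparing Taylor coefficients. For $|w|>q$ the left side is
at most $2^{|w|}$, and $\log2<\alpha$. The odd moments in \eqref{eq-mom} vanish, so
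$\nu$ is symmetric. As $\pi_j\le1$, we obtain
\[
\rho\le\Big(\frac q{q+1}\Big)^qM(\alpha/3)
=2\Big(\frac q{q+1}\Big)^q\Big(\frac{9q}{8q+1}\Big)^2 .
\]
For $q=2,\dots,6$ this is less than $0.997$, $0.985$, $0.975$, $0.969$, $0.964$. For
$q\ge7$ it is less than $2(7/8)^7(9/8)^2<0.995$.

In type II, $R_{m,\lambda}$ is the kernel of a linear map that depends algebraically on
$(P_1,P_2)$, defined on the polynomials of weight $\lambda$ and $\tau$-degree at most $m$.
So its dimension is upper semicontinuous. It depends only on the
$\mathrm{GL}_{p-1}$-orbit of the pencil $\langle P_1,P_2\rangle$. The closure of this
orbit contains a Borel-fixed pencil, and the only one is $\langle s_1^2,s_1s_2\rangle$.
Hence \eqref{eq-count}, and with it \eqref{eq-master} and \eqref{eq-exp}, hold for the
algebra of Lemma \ref{lem-model}(2).

Thus $M$ is explicit in each of the types II--VII. In Appendix \ref{app} we check that
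\eqref{eq-master} or \eqref{eq-exp} gives $\rho<1$ in all of them, for all $d$ and $q$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorems \ref{thm-pol} and \ref{thm-main}]
Theorem \ref{thm-pol} follows from Lemma \ref{lem-normal} and Propositions \ref{prop-lin}
and \ref{prop-nonlin}. With $L=-K_X$ it gives the inequality of Theorem \ref{thm-main}.

Suppose that equality holds. If $q\ge2$, we are in case (L) by Proposition
\ref{prop-nonlin}, and $X\cong\IP^p\times\IP^q$ by Proposition \ref{prop-lin}. If $q=1$,
the volume is $2n^n$, and $X$ is $\IP^{n-1}\times\IP^1$ or $Q^n$ by
\cite[Theorem 1.1]{LM25}. If $q=0$, the volume is $(n+1)^n$, and $X\cong\IP^n$ by
\cite{Fuj18}. Conversely, these manifolds have the stated volumes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ric}]
The manifold $X$ is Fano, so $L=[\omega]/2\pi$ is an ample $\IR$-class. The Ricci bound
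implies that $-K_X-L$ is nef and $\delta(L)\ge1$ (\cite{Zha21}; see also
\cite[\S2.1]{LMZ26}). In particular $\deg f^*L\le d$. The function $\delta$ is continuous
on the ample cone \cite{Zha21} and homogeneous of degree $-1$. So for $0<\ep<1$, Theorem
\ref{thm-pol} applies to all rational classes near $(1-\ep)L$. Now let $\ep\to0$.
\end{proof}

\subsection{Examples and questions}

\begin{ex}
The estimates in the nonlinear case have little room. For $Q^{p+1}\times\IP^{q-1}$ and a
line in the first factor, we are in type I and $\rho=2(q/(q+1))^q$. For a line in
$G(2,5)$ we have $(p,q)=(4,2)$, the type is II, and $\rho=78125/84375=25/27$.
\end{ex}

\begin{ques}
In case {\rm(N)} with $q\ge2$, is $\rho\le25/27$ for every K-semistable Fano manifold?
\end{ques}

\begin{ques}
For $3\le d\le n-1$, does equality in Corollary \ref{cor-ric} force $(X,\omega)$ to be the
K\"ahler--Einstein product $\IP^{d-1}\times\IP^{n-d+1}$?
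\end{ques}

\appendix
\section{The numerical estimates}\label{app}

We prove $\rho<1$ in types II--VII. Lemma \ref{lem-model} gives the following data.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|l}
\text{type}&h&A_0&M(\mu)\\\hline
\text{II}&2&2&(5+\mu)\big/\big((1-\mu)^2(1+\mu)^3(1+2\mu)\big)\\
\text{III}&2&5&(5+5\mu+2\mu^2)\big/\big((1-\mu)^2(1+\mu)(1+2\mu)^3(1+3\mu)\big)\\
\text{IV(a)}&2&6&(2+\mu)^2\big/\big((1-\mu)^2(1+\mu)^2(1+2\mu)^4\big)\\
\text{V}&3&4&8\big/\big((1-\mu)^2(1+\mu)^6\big)\\
\text{VI(a)}&2&7&(2+\mu)^2\big/\big((1-\mu)^2(1+\mu)^3(1+2\mu)^4\big)\\
\text{VII}&4&6&16\big/\big((1-\mu)^2(1+\mu)^8\big)
\end{array}
\]

\subsection{Types II and III with small $q$}

Here we use \eqref{eq-master} and \eqref{eq-mom}. Put $\ep=1/d$. In type II,
$(m_0,m_1,m_2)=(5,14,42)$. In type III, $(m_0,\dots,m_4)=(5,35,182,786,3063)$ and
$\ep\le\frac15$.

\smallskip
\emph{Type II, $q=2$.} With $\theta=4$ we have $18\rho\le\langle(6-x)_+\rangle$. Let
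$\widehat\nu$ be the image of $w^{K-1}e^{-w}\dif w\otimes\nu$ under
$(w,\xi)\mapsto w\xi$, where $w>0$. By \eqref{eq-M} its Laplace transform is $M$, so it
has mass $5$ and first moment $14$. Put $\alpha=d/(d+2)$. Jensen's inequality in $w$ gives
\[
\langle(6-x)_+\rangle\le\pi_2\int(6-\alpha x)_+\,\dif\widehat\nu
\le\pi_2\Big(30-14\alpha+\alpha\int(x-6)_+\,\dif\widehat\nu\Big).
\]
The function $(1+2\mu)M=(1-\mu)^{-2}\big((1+\mu)^{-2}+4(1+\mu)^{-3}\big)$ is the Laplace
transform of a positive measure $\nu'$, and $\int e^{x/2}\dif\nu'=16$. So $\widehat\nu$ is
the convolution of $\nu'$ with the exponential law of mean $2$. For a random variable $E$
with that law, the expectation of $(E+x-6)_+$ is at most $2e^{(x-6)/2}$. Hence
$\int(x-6)_+\dif\widehat\nu\le32e^{-3}<1.6$, and
\[
18\rho\le\frac{d\,(17.6\,d+60)}{(d+1)(d+2)}<18,
\]
because $0.4d^2-6d+36>0$.

\smallskip
\emph{Type II, $q=3$.} With $\theta=4$ we have
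$256\rho\le\langle(9-x)^2\rangle=405\pi_2-252\pi_3+84\pi_4$. Subtracting the right side
from $256$ and dividing by $\pi_4$ gives
\[
19+267\ep+386\ep^2+1536\ep^3>0 .
\]

\emph{Type III, $q=3$.} With $\theta=6$ we have
$384\rho\le\langle(14-x)^2\rangle=980\pi_2-980\pi_3+364\pi_4$. Subtracting from $384$ and
dividing by $\pi_4$ gives
\[
20+344\ep-1656\ep^2+2304\ep^3 .
\]

\emph{Type III, $q=4$.} With $\theta=4$ we have $5625\rho\le\langle(15-x)_+^3\rangle$.
Since $48w_+^3\le w^2(w+12)^2$,
\[
270000\rho\le820125\pi_2-1190700\pi_3+936936\pi_4-396144\pi_5+73512\pi_6 .
\]
Subtracting from $270000$ and dividing by $\pi_6$ gives
\[
26271+404946\ep+1945305\ep^2+5892750\ep^3-24435000\ep^4+32400000\ep^5 .
\]

\emph{Type III, $q=5$.} With $\theta=4$ we have
\[
6998.4\rho\le\tfrac1{24}\langle(18-x)^4\rangle
=21870\pi_2-34020\pi_3+29484\pi_4-14148\pi_5+3063\pi_6 .
\]
Subtracting from $6998$ and dividing by $\pi_6$ gives
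\[
749+12414\ep+51320\ep^2+247770\ep^3-706948\ep^4+839760\ep^5 .
\]
In each of the last three polynomials, the negative term is smaller in absolute value than
the preceding term when $\ep\le\frac15$. So all three are positive, and $\rho<1$.

\subsection{The dependence on $d$}

In the remaining cases we use Lemma \ref{lem-exp}. We first bound $\Delta$. For
$\alpha\ge2$ and $0\le\mu<1$,
\[
\frac{\alpha\mu}{1+\mu}-\frac{2\mu}{1-\mu}\le\frac{(\sqrt\alpha-\sqrt2)^2}2 .
\]
With $\alpha=5,6,8$, this allows $\chi=0.34$, $0.54$, $1$ in types II, V, VII. In these
three types we get $\Delta\le0$. In type V with $d\le24$ we get
\[
\Delta\le\frac3{2d+0.5}-\frac{2.46^2}{2d+1.64}<-0.06 .
\]
In type VI we take $\chi=2$, and $d\ge25$ gives $\Delta\le0.039$.

In types III and IV we only use $\mu\le\frac13$. On $[0,\frac13]$ the function
$-\mu M'/M$ is concave. Its maximum is less than $0.73$ in type III (attained near
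$\mu=0.24$), less than $0.86$ in type IV(a), and less than $0.70$ in type IV(c) (both near
$\mu=0.27$). In type IV(c) we have used
\[
M=\frac{2(2+\mu)}{(1-\mu)^2(1+\mu)^4(1+2\mu)^2},
\]
which is the case of two weights $a_i=2$. With one such weight, $-\mu M'/M$ is smaller.
These values of $\chi$ give
\[
\Delta\le0.027\ \ (\text{III},\ d\ge5),\quad
\Delta\le0.048\ \ (\text{IV(a)},\ d\ge6),\quad
\Delta\le0.025\ \ (\text{IV(c)},\ d\ge5).
\]
For $d\le8$ one checks this directly. For $d\ge9$ it follows from
$\Delta\le(2-\alpha^2)/(2d+\frac12)+\alpha^2/(4d^2)$, where $\alpha=2-\chi$.

\subsection{The dependence on $q$}

Table \ref{tab} gives a choice of $\mu$ for each range of $q$, the value $\ell(\mu)$
rounded to four places, and an upper bound on that range for
\[
\Sigma=\sigma_h(q)+\sum_{j>h}\varphi(b_j\mu)+\ell(\mu).
\]
The function $\sigma_h(q)=\sum_{j=q+1-h}^q\big(1-j\log(1+1/j)\big)$ is convex and
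decreasing in $q$. In each row, the sum over $j>h$ is affine in $q$, and it is constant
when the range is unbounded. So each bound need only be checked at the finite endpoints of
its range.

In type V we take all $b_j=2$, except in the row marked $*$. There we take $b_j=2$ for
$j\le9$ and $b_j=1/\mu$ for $j>9$.

\begin{table}[ht]
\centering
\caption{Bounds for the right side of \eqref{eq-exp}.}\label{tab}
$\begin{array}{l|c|c|r|r|c}
\text{type}&q&\mu&\ell(\mu)&\Sigma\le&\Delta\le\\\hline
\text{II}&4&1/4&-0.3413&-0.021&0\\
&\ge5&1/3&-0.2223&-0.026&\\\hline
\text{III}&6&0.28&-0.2532&-0.032&0.027\\
&7\text{--}15&0.3&-0.2018&-0.034&\\
&\ge16&1/3&-0.1058&-0.043&\\\hline
\text{IV(a)}&3&0.2&-0.4873&-0.050&0.048\\
&4\text{--}6&1/4&-0.3709&-0.051&\\
&7\text{--}15&0.3&-0.2256&-0.058&\\
&\ge16&1/3&-0.1131&-0.051&\\\hline
\text{V},\ r\le9&3\text{--}4&1/4&-0.6841&-0.051&0\\
&5\text{--}6&1/3&-0.5024&-0.015&\\
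&7\text{--}9&0.39&-0.3478&-0.002&\\
&\ge10\ (*)&0.39&-0.3478&-0.020&\\\hline
\text{V},\ r\ge10,\ d\le24&10\text{--}30&0.45&-0.1543&0.042&-0.06\\
&31\text{--}100&0.48&-0.0450&0.050&\\
&\ge101&1/2&0.0329&0.048&\\\hline
\text{VI(a)}&10\text{--}19&0.3&-0.1879&-0.044&0.039\\
&20\text{--}61&0.32&-0.1172&-0.052&\\
&\ge62&1/3&-0.0675&-0.051&\\\hline
\text{VII}&4\text{--}8&0.3&-0.8130&-0.072&0\\
&9\text{--}30&0.45&-0.3042&-0.027&\\
&\ge31&1/2&-0.0848&-0.018&
\end{array}$
\end{table}

In every row $\Delta+\Sigma<0$, so $\rho<1$. The remaining subtypes reduce to these rows,
with the same values of $\mu$.

\smallskip
\emph{Type IV(b).} If $d\ge6$, then $A_0=6$, and $M$ is at most the function of type IV(a)
because $(1+\mu/2)^2\ge1+\mu$. So the bound for IV(a) applies. If $d=4$ or $5$, then
$\ell$ differs from that of IV(a) by $(d-2)\varphi(1+\mu/2)-2\varphi(1+\mu)\le0$. Moreover
\[
-\frac{\mu M'}M=\frac{8\mu}{1+2\mu}-\frac{2\mu}{1-\mu}+\frac{(d-4)\mu}{2+\mu}
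\le\frac23+\frac{d-4}7 .
\]
This gives $\Delta\le0.013$ for $d=4$ and $\Delta\le0.045$ for $d=5$.

\smallskip
\emph{Types IV(c) and VI(b).} Here $\ell$ exceeds that of IV(a) by at most
\[
-\mu+\log\frac{2(1+2\mu)^2}{(2+\mu)(1+\mu)^2}.
\]
This is less than $0.014$ at $\mu=0.2$, and negative at $\mu=\frac14$, $0.3$, $0.32$,
$\frac13$. In type IV(c) we conclude from $0.014+0.025<0.048$. In type VI(b) we conclude
because $\ell$ of VI(a) is $\ell$ of IV(a) plus $\varphi(1+\mu)\ge0$.

\smallskip
\emph{Type VI(c).} Here $A_0=3$ and $M=4(1-\mu)^{-2}(1+\mu)^{-5}$, and at most one $j>2$
has $b_j=2$. At $\mu=0.3$, $0.32$, $\frac13$, the sum $\ell(\mu)+\varphi(2\mu)$ is less
than $-0.20$, $-0.18$, $-0.16$. These are below the values of $\ell$ in type VI(a), so the
bound for VI(a) applies.

\smallskip
This completes the proof of Proposition \ref{prop-nonlin}.

\end{document}
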